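\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\arabic*)}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\polyn}{\mathbb{C}[\mathbf{z}]}
\newcommand{\Tbf}{\mathbf{T}}
\newcommand{\SArm}{\mathrm{SA}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\re}{\operatorname{Re}}

\title{On the Growth of the Schur--Agler Norm on the Tridisc}
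\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the best constant in von Neumann's inequality for three commuting contractions and polynomials of degree $n$ is at least a constant multiple of $(\log n/\log\log n)^{3/4}$. The best known upper bound is of order $\log n$. The same lower bound holds for homogeneous polynomials of degree $n$ in four variables, and for triples of nilpotent $n\times n$ matrices. The operators are obtained from a quadratic form that decreases under multiplication by each variable, and the polynomials from an analytic damping argument that is special to three variables. The proof is elementary and self-contained.

\medskip
\noindent Keywords: Schur--Agler norm, von Neumann's inequality, commuting contractions, tridisc, weighted shifts

\noindent MSC (2020): Primary 47A13; Secondary 47A30, 47A60, 32A35
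\end{abstract}

\section{Introduction}

In 1951, von Neumann \cite{vN} showed that $\|p(T)\|\le\|p\|_\infty$ whenever $T$ is a Hilbert space contraction and $p$ is a polynomial. In 1963, And\^o \cite{Ando} extended this to commuting pairs. A decade later, Varopoulos \cite{Varo} and Crabb and Davie \cite{CD} found commuting triples that violate the inequality. The size of the violation is measured by the Schur--Agler norm $\|f\|_{\SArm}$ of a holomorphic function $f$ on $\DD^d$, which is the supremum of $\|f(\Tbf)\|$ over all commuting $d$-tuples $\Tbf$ of strict contractions. Put
\[
\widetilde C(d,n)=\sup\left\{\frac{\|p\|_{\SArm}}{\|p\|_\infty}~:~0\neq p\in\mathbb C[z_1,\ldots,z_d]\text{ has degree at most }n\right\},
\]
and let $C(d,n)$ be the corresponding supremum over homogeneous polynomials of degree $n$. The behavior of these constants as $n\to\infty$ is an old problem, discussed in \cite[Chapter 5]{Paulsen} and \cite[Chapter 1]{Pisier}.

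Dixon \cite{Dixon} estimated $C(d,n)$ for fixed $n$ and large $d$. For fixed $d\ge3$, Hartz \cite[Proposition 3.1 and Theorem 1.1]{Hartz} proved that
\[
\widetilde C(d,n)\lesssim_d(\log(n+1))^{d-2},\qquad C(d,n)\lesssim_d(\log(n+1))^{d-3}.
\]
The first two sequences that can be unbounded are therefore $\widetilde C(3,n)$ and $C(4,n)$, and both are $O(\log n)$. Hartz and Wang \cite{HW} expressed the Schur--Agler norm through a cone $\LLL_c$ of positive operators. They showed that the mechanism behind the examples in \cite{CD,Dixon,Varo} produces only bounded ratios when $d$ is fixed. The recent preprint \cite{Triples} announces that $\widetilde C(3,n)$ is unbounded. Its text was not available to us, and we do not use it.

Our main result shows that the upper bound is correct up to a factor of $(\log n)^{1/4+o(1)}$.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that for all $n\ge16$,
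\[
\widetilde C(3,n)\ge c\left(\frac{\log n}{\log\log n}\right)^{3/4}.
\]
\end{thm}

The construction also gives the following.

\begin{cor}\label{cor:main}
\begin{enumerate}
\item For $n\ge16$, we have $C(4,n)\ge c(\log n/\log\log n)^{3/4}$.
\item For $n\ge16$, there are commuting nilpotent contractive $n\times n$ matrices $T_1,T_2,T_3$ and a polynomial $p\ne0$ with $\|p(\Tbf)\|\ge c(\log n/\log\log n)^{3/4}\|p\|_\infty$.
\item For $0<\theta<3/4$, there is a function $f$ in the tridisc algebra with $\|f\|_{\SArm}=\infty$ whose modulus of continuity on $\TT^3$ is $O((\log\frac1\delta)^{-\theta})$ as $\delta\to0$.
\end{enumerate}
\end{cor}

In (2), the ratio is $O((\log n)^3)$ by a theorem of Daher \cite[Corollary 4.21]{Pisier}. In (3), the Besov estimate \cite[Theorem 1.2]{Hartz} rules out $\theta>1$. We do not determine the optimal exponent in Theorem \ref{thm:main}; it lies between $3/4$ and $1$.

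The proof rests on three observations.
\begin{enumerate}
\item The least decreasing weight on $\ZZ^3$ with prescribed lower bounds for its decrements is a maximum over increasing paths. Hence many perturbations of a weighted shift can be made at a bounded total cost, provided that no path meets too many of them.
\item The cost of a perturbation is governed by the lengths of chains in the three planar projections of its frequency set. These chains can be much shorter than the size of the set, as in the extremal examples for the Erd\H os--Szekeres theorem \cite{ES}.
\item Of two incomparable points in $\NN^3$, one exceeds the other in exactly one coordinate. This allows us to control the overlap of polynomials living at incomparable scales by using conjugate functions in a single variable.
\end{enumerate}

Several ideas come from earlier work. The description of cyclic tuples by quadratic forms is that of \cite{HW}, and goes back to Agler \cite{Agler}. Our way of coupling a shift to a backward shift is modeled on Foguel--Hankel operators (see \cite[Chapter 10]{Paulsen} and \cite{Hartz}) and on Dixon's examples as interpreted in \cite{HW}. The exponential damping follows Jones \cite{Jones}, and one-variable analytic cut-offs were used on the bidisc by Kislyakov and Xu \cite{KX}. Nested dilations at incomparable scales also appear in the counterexample to Nehari's theorem on the bidisc of Ma, Lu and Zu \cite{MLZ}.

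Section \ref{sec:pre} fixes notation. Section \ref{sec:L} gives a criterion for a functional to be a matrix coefficient of commuting contractions. The basic step of the construction is carried out in Section \ref{sec:step} and iterated three times in Section \ref{sec:iteration}. We build the polynomial in Section \ref{sec:poly} and finish the proofs in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Laurent polynomials}
From now on $d=3$ and $\polyn=\mathbb C[z_1,z_2,z_3]$. Inequalities between vectors, strict or not, are understood in each coordinate. Scalars are identified with constant vectors, $e_1,e_2,e_3$ is the standard basis, and $Q^t=(Q^{t_1},Q^{t_2},Q^{t_3})$.

We regard a Laurent polynomial $f=\sum_{\alpha\in\ZZ^3}\widehat f(\alpha)z^\alpha$ as a function on $\TT^3$. Its set of frequencies is $\spec f=\{\alpha:\widehat f(\alpha)\ne0\}$. For $a\in\NN_0^3$, we write $\deg f\le a$ if $-a\le\alpha\le a$ on $\spec f$, and we put
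\[
\PPP(a)=\{f:\alpha\ge-a\text{ for all }\alpha\in\spec f\},\qquad
\Omega(a)=\{\alpha\in\ZZ^3:\alpha_j\le a_j\text{ for at least two }j\}.
\]
One should think of $\Omega(a)$ as a neighborhood of the three coordinate axes. For $w:\ZZ^3\to[0,\infty)$, let
\[
\|f\|_w^2=\sum_\alpha w(\alpha)|\widehat f(\alpha)|^2,\qquad D_wf=\sum_\alpha w(\alpha)\widehat f(\alpha)z^\alpha .
\]
We write $\|f\|_\Pi$ if $w$ is the indicator function of a set $\Pi$, and $\|f\|_2$ if $w=1$. A \emph{quadratic form} will always be the square of the seminorm of a semi-inner product.

\subsection{Costs and potentials}
A \emph{path} is a finite sequence in $\ZZ^3$ whose steps are of the form $\alpha\to\alpha+e_i$. A \emph{cost} is a triple $c=(c_1,c_2,c_3)$ of nonnegative functions on $\ZZ^3$. The step $\alpha\to\alpha+e_i$ is charged $c_i(\alpha)$, and $\|c\|$ denotes the supremum of the total charges of all paths.

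If $\|c\|<\infty$, the \emph{potential} $w(\alpha)$ of $c$ is the supremum of the total charges of the paths starting at $\alpha$. Clearly,
\begin{equation}\label{eq:potential}
0\le w\le\|c\|,\qquad w(\alpha)-w(\alpha+e_i)\ge c_i(\alpha).
\end{equation}
If $c$ is supported in $\{\alpha\le b\}$, then so is $w$.

\subsection{An inequality for tournaments}

\begin{lem}\label{lem:tournament}
Let $\to$ be an irreflexive relation on a finite set such that any two distinct elements are related in at least one direction. Let $0\le B_\nu\le1$ and $S_\nu=\sum_{\nu'\to\nu}B_{\nu'}$. Then $\sum_\nu B_\nu e^{-S_\nu}\le3$.
\end{lem}

\begin{proof}
For $u\ge0$, let $\beta(u)=\sum_{S_\nu\le u}B_\nu$. Expanding the square gives
\[
\beta(u)^2\le\sum_{S_\nu\le u}(B_\nu^2+2B_\nu S_\nu)\le(1+2u)\beta(u).
\]
Hence $\sum_\nu B_\nu e^{-S_\nu}=\int_0^\infty\beta(u)e^{-u}\,du\le\int_0^\infty(1+2u)e^{-u}\,du=3$.
\end{proof}

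\section{A Method of Constructing Commuting Contractions}\label{sec:L}

\begin{lem}\label{lem:criterion}
Let $L$ be a quadratic form and $Y$ a bilinear form on $\polyn$, and let $b\in\NN^3$. Write $\Delta_i(f)=L(f)-L(z_if)$. Suppose that
\begin{enumerate}
\item $Y(1,\cdot)=0$;
\item $2|Y(z_if,g)-Y(f,z_ig)|\le\Delta_i(f)+\Delta_i(g)$ for all $f,g\in\polyn$ and all $i$;
\item $L(z^\alpha)=0$ and $Y(z^\alpha,\cdot)=0$ unless $\alpha\le b$.
\end{enumerate}
Then there is a commuting triple $\Tbf$ of nilpotent contractions on a Hilbert space of dimension at most $\prod_j(b_j+1)$ such that
\[
|Y(p,1)|\le L(1)\,\|p(\Tbf)\|,\quad\forall p\in\polyn.
\]
\end{lem}

\begin{proof}
Let $R(f)=\sup_{g\in\polyn}\{2\re Y(f,g)-L(g)\}\in[0,\infty]$. This is the squared norm of the functional $Y(f,\cdot)$ with respect to the seminorm $L^{1/2}$. By (2),
\[
2\re Y(z_if,g)-L(g)\le2\re Y(f,z_ig)-L(z_ig)+\Delta_i(f)\le R(f)+\Delta_i(f).
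\]
Thus $\widetilde L=L+R$ satisfies $\widetilde L(z_if)\le\widetilde L(f)$. By (1), $\widetilde L(1)=L(1)$. It follows that $R$ is finite on monomials, hence on $\polyn$, and that $\widetilde L$ is a quadratic form.

Let $T_i$ be multiplication by $z_i$ on $\polyn/\{\widetilde L=0\}$, normed by $\widetilde L^{1/2}$. These are commuting contractions. Nilpotency and the bound on the dimension follow from (3). Finally,
\[
|Y(p,1)|^2\le R(p)L(1)\le\widetilde L(p)L(1)\le\|p(\Tbf)\|^2L(1)^2.\qedhere
\]
\end{proof}

In the language of \cite{HW}, the form $\widetilde L$ belongs to $\LLL_c$, and the functional $Y(\cdot,1)$ has dual Schur--Agler norm at most $L(1)$.

\section{The Basic Step}\label{sec:step}

For the rest of the construction, fix an integer $K\ge2$ and put $Q=8K^3$. Let
\[
\AAA=\{m\in\NN_0^3~:~m_1<K^3,\ m_3<K^2,\ m_1+m_2+Km_3=2K^3-1\}.
\]
This set has $K^5$ elements. No two of them are comparable, and each is determined by any two of its coordinates.

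\begin{construction}\label{con:step}
Let $t\in\NN_0^3$ and $\ell\in\NN^3$. For $m\in\AAA$, define
\[
t^m_j=t_j+m_j(\ell_j+4),\qquad N^m=Q^{t^m},\qquad a^m=Q^{t^m+3},\qquad b^m=Q^{t^m+3+\ell}.
\]
We say that $\alpha_j$ has \emph{level} $m_j$ if $N^m_j\le\alpha_j<Qb^m_j$. Different levels correspond to disjoint intervals, which move to the right as the level increases.

Fix $m$, drop it from the notation, and write $x_j=\alpha_j/N_j$. Let
\[
\lambda_0=8(N_1,N_2,-N_3),\qquad\lambda_1=8Q(N_1,-N_2,-N_3),\qquad\lambda_2=8Q^2(-N_1,N_2,-N_3),
\]
and
\[
v=K^{-4}\sum_{k_0=0}^{K^3-1}\ \sum_{k_1,k_2=0}^{K-1}z^{k_0\lambda_0+k_1\lambda_1+k_2\lambda_2}.
\]
Let $\rho$ be equal to $1$ on $(-\infty,1]$, equal to $0$ on $[2,\infty)$, and affine on $[1,2]$. With $(h_1,h_2,h_3)=(1,1,Q)$, put
\[
\tau_s(\alpha)=\prod_{j\ne s}\rho(x_j/h_s),\qquad\chi=(1-\tau_1)(1-\tau_2)(1-\tau_3),\qquad Af=v\cdot D_\chi f.
\]
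Thus $A$ removes the frequencies near the axes and then multiplies by $v$. When $m$ varies, we write $v_m$, $\chi_m$ and $A_m$.
\end{construction}

Consider a nontrivial combination $\xi=k_0\lambda_0+k_1\lambda_1+k_2\lambda_2$ with integers $|k_0|<K^3$ and $|k_1|,|k_2|<K$. Since $K^3<Q$ and $K^3+QK<Q^2$, each coordinate of $\xi$ has the sign of the corresponding coordinate of the last nonzero summand, and
\begin{equation}\label{eq:separation}
8N_j\le|\xi_j|\le8KQ^2N_j\le a_j/4,\qquad j=1,2,3.
\end{equation}
If $k_0=0$, then even $|\xi_j|\ge8QN_j$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item The polynomials $v$ and $|v|^2$ have nonnegative coefficients and degree at most $a/4$. Moreover, $\|v\|_\infty=v(1,1,1)=K$ and $\|v\|_2^2=K^{-3}$.
\item The function $\chi$ is nondecreasing, vanishes on $\Omega(N)$, and equals $1$ off $\Omega(2QN)$.
\item The map $A$ takes $\PPP(N)$ into $\PPP(a)$, and $\spec(A(z_if)-z_iAf)\subset\Omega(a)$ for all $f$.
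\item If $f$ has no frequency $\alpha<Qb$, then $vf$ and $Af$ have no frequency $\alpha\le b$.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (1) follows from \eqref{eq:separation}, and (2) from the definition. With $\chi'_i(\alpha)=\chi(\alpha+e_i)-\chi(\alpha)$, we have
\begin{equation}\label{eq:commutator}
A(z_if)=z_i\big(Af+v\cdot D_{\chi_i'}f\big).
\end{equation}
By (2), $\chi'_i$ is supported in $\Omega(2QN)$. Now (3) follows from $2QN+a/4+1\le a$, and (4) from $Qb-a/4>b$.
\end{proof}

We need to locate the support of $\chi'_i$ more precisely. For $\{i,j,s\}=\{1,2,3\}$, let $Z_{i,s}$ be the set of all $\alpha$ with $-N\le\alpha<Qb$ such that
\begin{equation}\label{eq:Z}
h_s\le x_i<2h_s,\qquad x_j<2h_s,\qquad\max(x_j,x_s)\ge1,\qquad\text{and}\quad x_s\ge1\ \text{ if }j=3.
\end{equation}
Let $Z_0=\{N\le\alpha<Qb\}$ and $(\kappa_1,\kappa_2,\kappa_3)=(K,K,1)$.

\begin{lem}\label{lem:Z}
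\begin{enumerate}
\item On $\{-N\le\alpha<Qb\}$, we have $0\le\chi'_i\le\sum_{s\ne i}(h_sN_i)^{-1}1_{Z_{i,s}}$.
\item There is a cost $g$ with $\|g\|\le30$ and $g_i\le2$ such that $g_i\ge(\kappa_sh_sN_i)^{-1}$ on $Z_{i,s}+\spec v$ whenever $s\ne i$.
\item If $\spec\varphi\subset Z_{i,s}$, then $\kappa_s\|v\varphi\|_2^2\le\|\varphi\|_{\theta_s}^2$, where
\[
\theta_1=\theta_2=K^{-2},\qquad\theta_3=3K^{-3}+3\cdot1_{Z_0}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The function $\tau_i$ does not depend on $\alpha_i$. So $\chi_i'(\alpha)$ is the sum over $s\ne i$ of the terms
\[
\big(\tau_s(\alpha)-\tau_s(\alpha+e_i)\big)\big(1-\tau_i(\alpha)\big)\big(1-\tau_j(\alpha')\big),
\]
where $j$ is the third index and $\alpha'$ is $\alpha$ or $\alpha+e_i$. The first factor lies in $[0,(h_sN_i)^{-1}]$ and vanishes unless the first two conditions in \eqref{eq:Z} hold. The second factor vanishes unless the third condition holds. If $j=3$, then $h_s=1$, so the first condition gives $\alpha_i'/N_i\le2\le Q$. The last factor is then $1-\rho(x_s/Q)$, which vanishes unless the fourth condition holds.

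(2) Let $\Sigma_1=\Sigma_2=\spec v$ and $\Sigma_3=\{k_1\lambda_1+k_2\lambda_2:0\le k_1,k_2<K\}$. For $\sigma\in\Sigma_s$, consider the tube
\[
\{\alpha~:~-h_s\le(\alpha_j-\sigma_j)/N_j\le3h_s\text{ for both }j\ne s\},
\]
and let $U_s$ be the union of these tubes. Then $Z_{i,s}+\spec v\subset U_s$. For $s=3$, this uses the fact that adding $k_0\lambda_0$ increases $x_1$ and $x_2$ by $8k_0\in[0,Q)$. Define
\[
g_i=\sum_{s\ne i}(\kappa_sh_sN_i)^{-1}1_{U_s}.
\]

Distinct elements $\sigma,\sigma'\in\Sigma_s$ differ by at least $8h_sN_j$ in each coordinate $j$. So if a path meets both of their tubes, then the two coordinates $j\ne s$ of $\sigma-\sigma'$ have the same sign. We read off these signs from the last nonzero summand.
\begin{itemize}
\item For $s=1$, that summand must be a multiple of $\lambda_1$. So $\sigma$ and $\sigma'$ have different $k_1$.
\item For $s=2$, it must be a multiple of $\lambda_2$. So $\sigma$ and $\sigma'$ have different $k_2$.
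\item For $s=3$, the two signs are always opposite.
\end{itemize}
Hence a path meets at most $\kappa_s$ tubes of $U_s$. From the points of one tube, it makes at most $5h_sN_i$ steps in each of the two directions $i\ne s$. Each $s$ therefore contributes at most $10$ to $\|g\|$.

(3) Suppose that, on $\spec\varphi$, one of the coordinates $x_k$ is confined to an interval of length less than $8$. By \eqref{eq:separation}, the translates of $\spec\varphi$ by the elements of $\spec v$ are disjoint, so $\|v\varphi\|_2^2=K^{-3}\|\varphi\|_2^2$. This settles the cases $s=1,2$, in which $1\le x_i<2$.

For $s=3$, split $\varphi=\varphi'+\varphi''+\varphi_0$ into parts with disjoint spectra, contained in $\{-1\le x_j<1\}$, in $\{-1\le x_3<1\}$ and in $Z_0$, respectively. The preceding paragraph applies to $\varphi'$ and $\varphi''$. Let $P=\sum_{k_0<K^3}z^{k_0\lambda_0}$. On $\spec(P\varphi_0)$ we have $-Q\le x_1\le3Q$, so the $K^2$ translates of this set by $\Sigma_3$ are disjoint. Thus
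\[
\|v\varphi_0\|_2^2=K^{-8}K^2\|P\varphi_0\|_2^2\le\|\varphi_0\|_2^2.
\]
Adding the three parts loses a factor of at most $3$.
\end{proof}

The next proposition is the main estimate. It combines $K^5$ costs into a single one, with a bound that does not depend on $K$.

\begin{prop}\label{prop:step}
For each $m\in\AAA$, let $c^m$ be a cost supported in $\{\alpha\le b^m\}$ with $\|c^m\|\le\Gamma$. Then there are weights $w^m\ge0$ supported in $\{\alpha\le b^m\}$ and a cost $c$ supported in $\bigcup_m\{\alpha<Qb^m\}$ such that $\|c\|\le144(\Gamma+30)^2$ and
\[
\sum_m\|A_mf\|^2_{c^m_i}\le\sum_m\Big(\|A_mf\|_{w^m}^2-\|A_m(z_if)\|_{w^m}^2\Big)+\|f\|_{c_i}^2
\]
for all $f\in\PPP(Q^t)$ and $i=1,2,3$.
\end{prop}

\begin{proof}
Put $W=\Gamma+30$. We first fix $m$. Let $g$ be the cost from Lemma \ref{lem:Z}, and let $w=w^m\le W$ be the potential of $c^m+1_{\{\alpha\le b\}}g$. Write $y=Af$ and $u=v\cdot D_{\chi_i'}f$, so that $A(z_if)=z_i(y+u)$ by \eqref{eq:commutator}. Since $f\in\PPP(N)$, Lemma \ref{lem:Z} (1) and Lemma \ref{lem:basic} (4) show that the coefficients of $u$ on $\{\alpha\le b\}$ agree with those of $\sum_{s\ne i}v\varphi_s$, where
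\[
\spec\varphi_s\subset Z_{i,s},\qquad|\widehat{\varphi_s}|\le(h_sN_i)^{-1}|\widehat f|.
\]
Let $\alpha\le b$ and $\widehat u(\alpha)\ne0$. Then $0<g_i(\alpha)\le2\le W$. Suppressing the argument $\alpha$, we obtain from \eqref{eq:potential} and Lemma \ref{lem:Z} (2) that
\begin{align*}
w(\alpha+e_i)|\widehat y+\widehat u|^2
&\le\big(w(\alpha+e_i)+g_i\big)|\widehat y|^2+\Big(\frac{W^2}{g_i}+W\Big)|\widehat u|^2\\
&\le(w-c^m_i)|\widehat y|^2+4W^2\sum_{s\ne i}\kappa_sh_sN_i\,|\widehat{v\varphi_s}|^2.
\end{align*}
The resulting inequality also holds if $\widehat u(\alpha)=0$, by \eqref{eq:potential}. It holds if $\alpha\not\le b$ as well, because the weights then vanish. Summing over $\alpha$ and using Lemma \ref{lem:Z} (3), we get
\[
\|A(z_if)\|_w^2\le\|Af\|_w^2-\|Af\|^2_{c^m_i}+4W^2\sum_{s\ne i}\sum_{\alpha\in Z_{i,s}}\frac{\theta_s(\alpha)}{h_sN_i}|\widehat f(\alpha)|^2 .
\]
We now restore the index $m$ and sum over it. The required inequality holds with
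\begin{equation}\label{eq:cost}
c_i=4W^2\sum_{s\ne i}\sum_{m\in\AAA}\frac{\theta^m_s\,1_{Z^m_{i,s}}}{h_sN^m_i}.
\end{equation}

It remains to show that the double sums in \eqref{eq:cost} charge any path at most $36$ in total. For a given value of $m_i$, a path makes at most $h_sN_i^m$ steps in direction $i$ from points with $h_s\le x_i<2h_s$. We distinguish three kinds of terms.

\emph{Terms with $i=3$, and the constant part of the terms with $s=3$.} If $\alpha\in Z^m_{i,s}$, then $\alpha_i$ has level $m_i$, and $\alpha_k$ has level $m_k$ for at least one $k\ne i$. Since two coordinates determine $m$, a point lies in $Z^m_{i,s}$ for at most two $m$. So $\sum_m(h_sN_i^m)^{-1}1_{Z^m_{i,s}}$ charges a path at most twice the number of possible values of $m_i$. This number is $K^2$ for $i=3$, and at most $2K^3$ for $i=1,2$. The two pairs $(3,s)$ thus contribute at most $2\cdot2K^2\cdot K^{-2}=4$. The constant parts of the two pairs $(i,3)$ contribute at most $2\cdot4K^3\cdot3K^{-3}=24$.

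\emph{The part $3\cdot1_{Z_0^m}$ of the terms with $s=3$.} On $Z^m_0$, the three levels are $m_1,m_2,m_3$. As the elements of $\AAA$ are incomparable, a path meets $Z_0^m$ for at most one $m$. The contribution is at most $2\cdot3=6$.

\emph{Terms with $\{i,s\}=\{1,2\}$.} By the last condition in \eqref{eq:Z}, $\alpha_1$ and $\alpha_2$ have levels $m_1$ and $m_2$ on $Z^m_{i,s}$. If a path meets these sets for two different $m$, then the two pairs $(m_1,m_2)$ are distinct and comparable. They have different sums, so the values of $m_3$ differ. Hence at most $K^2$ values of $m$ occur, and the contribution is at most $2\cdot K^2\cdot K^{-2}=2$.
\end{proof}

\section{The Operator Tuple}\label{sec:iteration}

The basic step uses only $K^2$ levels in the third variable, but about $K^3$ levels in the other two. To balance this, we nest three copies of it, giving each variable the special role once.

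\begin{construction}\label{con:iteration}
Let $\ell^0=(6,6,6)$. For $r=1,2,3$, let
\[
\ell^r_j=\begin{cases}K^2(\ell^{r-1}_j+4)&\text{if }j=r,\\ 2K^3(\ell^{r-1}_j+4)&\text{if }j\ne r.\end{cases}
\]
By \emph{step $r$} we mean Construction \ref{con:step} with $\ell=\ell^{r-1}$, where the roles of the coordinates $r$ and $3$ are exchanged throughout Section \ref{sec:step}, including in the definition of $\AAA$. In step $r$, we have $Qb^m\le Q^{t+\ell^r}$. For $t\in\NN_0^3$, define indexed families of pairs by
\[
\VVV_0(t)=\{(1,Q^t)\},\qquad
\VVV_r(t)=\{(v_mV,a)~:~m\in\AAA,\ (V,a)\in\VVV_{r-1}(t^m+3)\},
\]
where $v_m$ and $t^m$ come from step $r$.
\end{construction}

The family $\VVV_r(t)$ has $K^{5r}$ members. By Lemma \ref{lem:basic} (1) and induction, each $(V,a)\in\VVV_r(t)$ satisfies
\begin{equation}\label{eq:leaf}
Q^t\le a,\qquad Q^6a\le Q^{t+\ell^r},\qquad\deg V\le a-Q^t,\qquad\deg|V|^2\le a-Q^t.
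\end{equation}
Since $\ell^{r-1}+4\le2\ell^{r-1}$, we also have
\begin{equation}\label{eq:length}
\ell^3\le192K^8.
\end{equation}
For $a\in\NN^3$, let
\[
\Pi_i(a)=\{\alpha\le Q^6a~:~\alpha_i=Q^5a_i-1,\text{ and }\alpha_j\ge Q^5a_j\text{ for exactly one }j\ne i\}.
\]
This set is disjoint from $\Omega(2a)$. Put $\Gamma_0=3$ and $\Gamma_r=144(\Gamma_{r-1}+30)^2$.

\begin{lem}\label{lem:iteration}
For $0\le r\le3$ and $t\in\NN_0^3$, there are a quadratic form $F$ on the Laurent polynomials and a cost $c$ with $\|c\|\le\Gamma_r$ such that
\begin{enumerate}
\item $F(z^\alpha)=0$ for $\alpha\in\Omega(Q^t)$;
\item $F(z^\alpha)=0$ and $c(\alpha)=0$ unless $\alpha\le Q^{t+\ell^r}$;
\item for all $f\in\PPP(Q^t)$ and all $i$,
\[
\sum_{(V,a)\in\VVV_r(t)}\|Vf\|_{\Pi_i(a)}^2\le F(f)-F(z_if)+\|f\|_{c_i}^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $r=0$, take $F=0$ and $c_i=1_{\Pi_i(Q^t)}$. A path is charged at most once in each direction.

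Let $r\ge1$, and let $F_m$ and $c^m$ be given by the induction hypothesis for $r-1$ and $t^m+3$. Take $w^m$ and $c$ from Proposition \ref{prop:step}, and set
\[
F(f)=\sum_m\Big(F_m(A_mf)+\|A_mf\|_{w^m}^2\Big).
\]
Statements (1) and (2) follow from parts (2) and (4) of Lemma \ref{lem:basic}.

To prove (3), let $(V,a)\in\VVV_{r-1}(t^m+3)$. We have $\deg(v_mV)\le a$ and $2QN^m\le a$. So the frequencies of $v_mVf-VA_mf=v_mV\cdot D_{1-\chi_m}f$ lie in $\Omega(2a)$, and therefore
\[
\|v_mVf\|_{\Pi_i(a)}=\|VA_mf\|_{\Pi_i(a)}.
\]
The form $F_m$ vanishes on polynomials with frequencies in $\Omega(a^m)$. Thus Lemma \ref{lem:basic} (3) gives $F_m(z_iA_mf)=F_m(A_m(z_if))$. It also shows that the induction hypothesis applies to $A_mf$. Hence the left-hand side in (3) is at most
\[
\sum_m\Big(F_m(A_mf)-F_m(A_m(z_if))+\|A_mf\|^2_{c^m_i}\Big),
\]
and Proposition \ref{prop:step} finishes the proof.
\end{proof}

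From now on, write $\VVV_3(0)=\{(V_\nu,a_\nu)\}$. The index $\nu$ records the elements of $\AAA$ chosen in steps $3$, $2$ and $1$, and it takes $K^{15}$ values. Let $\gamma_\nu=2Q^5a_\nu-1$.

\begin{prop}\label{prop:tuple}
For every choice of signs $\varepsilon_\nu=\pm1$, there is a commuting triple $\Tbf$ of nilpotent contractions on a space of dimension at most $(Q^{192K^8}+1)^3$ such that
\[
\Big|\sum_\nu\varepsilon_\nu\,\widehat{V_\nu^2p}(\gamma_\nu)\Big|\le\Gamma_3\|p(\Tbf)\|,\quad\forall p\in\polyn.
\]
\end{prop}

\begin{proof}
Take $F$ and $c$ from Lemma \ref{lem:iteration} with $r=3$ and $t=0$. Let $w$ be the potential of $c$, and define $L(f)=F(f)+\|f\|_w^2$ on $\polyn$. Then $L(1)=w(0)\le\Gamma_3$, and \eqref{eq:potential} gives
\begin{equation}\label{eq:defect}
\Delta_i(f)=L(f)-L(z_if)\ge\sum_\nu\|V_\nu f\|^2_{\Pi_i(a_\nu)}.
\end{equation}
Let $\eta_\nu(\alpha)=1$ if $\alpha_j\ge Q^5a_{\nu,j}$ for at least two $j$, and $\eta_\nu(\alpha)=0$ otherwise. Define
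\[
Y(f,g)=\sum_\nu\varepsilon_\nu\sum_{\alpha+\beta=\gamma_\nu}\eta_\nu(\alpha)\,\widehat{V_\nu f}(\alpha)\,\widehat{V_\nu g}(\beta),\qquad f,g\in\polyn.
\]
Since $\deg V_\nu\le a_\nu$, we have $\eta_\nu=0$ on $\spec V_\nu$ and $\eta_\nu=1$ on $\gamma_\nu-\spec V_\nu$. Hence $Y(1,\cdot)=0$, and $Y(p,1)$ is the sum in the statement. Moreover,
\[
Y(z_if,g)-Y(f,z_ig)=\sum_\nu\varepsilon_\nu\sum_{\alpha+\beta=\gamma_\nu-e_i}\big(\eta_\nu(\alpha+e_i)-\eta_\nu(\alpha)\big)\widehat{V_\nu f}(\alpha)\,\widehat{V_\nu g}(\beta).
\]
In a nonzero term, $\alpha_i=Q^5a_{\nu,i}-1$, and exactly one other coordinate satisfies $\alpha_j\ge Q^5a_{\nu,j}$. By the choice of $\gamma_\nu$, the same two statements hold for $\beta$. Also $\alpha,\beta\ge-a_\nu$, so $\alpha,\beta\le\gamma_\nu+a_\nu\le Q^6a_\nu$. Thus $\alpha,\beta\in\Pi_i(a_\nu)$, and condition (2) of Lemma \ref{lem:criterion} follows from \eqref{eq:defect}.

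If $Y(z^\alpha,\cdot)\ne0$, then $\alpha\le\gamma_\nu+2a_\nu\le Q^6a_\nu$ for some $\nu$. By \eqref{eq:leaf} and Lemma \ref{lem:iteration} (2), condition (3) holds with $b=Q^{\ell^3}$. Now apply Lemma \ref{lem:criterion} and \eqref{eq:length}.
\end{proof}

\section{The Polynomial}\label{sec:poly}

Let $B_\nu=K^{-6}|V_\nu|^2$, so that $0\le B_\nu\le1$ on $\TT^3$. We would like to test Proposition \ref{prop:tuple} on the sum of the polynomials $\varepsilon_\nu K^{-6}z^{\gamma_\nu}\overline{V_\nu}^{\,2}$, whose moduli are the $B_\nu$. However, many of the $B_\nu$ can be large at the same point, so we first damp each summand.

For $\nu\ne\nu'$, let $r(\nu,\nu')$ be the largest $r$ such that $\nu$ and $\nu'$ make different choices in step $r$. Given $\nu$ and $r$, there are at most $K^{5r}$ indices $\nu'$ with $r(\nu,\nu')=r$.

\begin{lem}\label{lem:H}
Let $\nu\ne\nu'$ and $r=r(\nu,\nu')$. There are a coordinate $i$ with $a_{\nu',i}>a_{\nu,i}$ and a Laurent polynomial $H=H_{\nu,\nu'}$ such that
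\[
\|H\|_\infty\le1,\qquad\re H\ge B_{\nu'}-K^{-5r},\qquad\deg H\le a_{\nu'},
\]
and $\xi_i\ge Q^6a_{\nu,i}$ for all $\xi\in\spec H$.
\end{lem}

\begin{proof}
Let $m$ and $m'$ be the choices of $\nu$ and $\nu'$ in step $r$. Both are made with the same value of $t$. Since they are incomparable, $m'_i>m_i$ for some $i$. By \eqref{eq:leaf},
\[
a_{\nu',i}\ge N_i^{m'}\ge Qb_i^m\ge Q^6a_{\nu,i}.
\]

Write $B_{\nu'}=\beta_3\beta_2\beta_1$, where $\beta_k=K^{-2}|v|^2$ for the factor $v$ of $V_{\nu'}$ from step $k$. Let $N^{(k)}$ be the vector $N$ belonging to this factor. Then $N^{(r)}=N^{m'}$ and $N^{(k-1)}\ge Q^3N^{(k)}$. The coefficients of $\beta_k$ are nonnegative with sum $1$, and its constant coefficient is $K^{-5}$.

Expand the product into monomials. The terms that use the constant coefficients of all of $\beta_1,\ldots,\beta_r$ add up to $K^{-5r}\prod_{k>r}\beta_k$, which is at most $K^{-5r}$ on $\TT^3$. Let $h$ be the sum of the remaining terms, so that $h\ge B_{\nu'}-K^{-5r}$. For such a term, let $k\le r$ be the smallest index for which a nonzero frequency of $\beta_k$ is used. By \eqref{eq:separation}, the frequency $\xi$ of the term satisfies
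\[
|\xi_i|\ge8N_i^{(k)}-\sum_{k'>k}\tfrac14Q^3N_i^{(k')}\ge N_i^{(k)}\ge N_i^{m'}\ge Q^6a_{\nu,i}.
\]
The function $h$ is real, and its coefficients are nonnegative with sum at most $1$. Hence $H=2\sum_{\xi_i>0}\widehat h(\xi)z^\xi$ has real part $h$ and the stated properties.
\end{proof}

\begin{prop}\label{prop:poly}
There are $p_\nu\in\polyn$ with $\deg p_\nu\le Q^{\ell^3}$ such that
\[
\sum_\nu|p_\nu|\le62\ \text{ on }\TT^3,\qquad\text{and}\qquad\widehat{V_\nu^2p_\nu}(\gamma_\nu)\ge\frac1{512K^9}\ \text{ for all }\nu.
\]
\end{prop}

\begin{proof}
Write $\nu'\to\nu$ if $a_{\nu',j}>a_{\nu,j}$ for exactly one $j$. For $\nu\ne\nu'$, Lemma \ref{lem:H} shows that the sets $\{j:a_{\nu',j}>a_{\nu,j}\}$ and $\{j:a_{\nu,j}>a_{\nu',j}\}$ are both nonempty. They are disjoint subsets of $\{1,2,3\}$, so one of them is a singleton. Thus Lemma \ref{lem:tournament} applies to the relation $\to$. Put
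\[
G_\nu=\sum_{\nu'\to\nu}H_{\nu,\nu'},\qquad S_\nu=\sum_{\nu'\to\nu}B_{\nu'}.
\]
By Lemma \ref{lem:H} and the count preceding it,
\begin{equation}\label{eq:G}
\|G_\nu\|_\infty\le K^{15},\qquad\re G_\nu\ge S_\nu-3.
\end{equation}
If $\nu'\to\nu$, then the coordinate $i$ from Lemma \ref{lem:H} is the only one in which $a_{\nu'}$ exceeds $a_\nu$. Consequently, every $\xi\in\spec G_\nu$ satisfies
\begin{equation}\label{eq:specG}
\xi\ge-a_\nu,\qquad\text{and}\qquad\xi_i\ge Q^6a_{\nu,i}\ \text{ for some }i.
\end{equation}

Let $J=8K^{15}$ and $E(u)=\sum_{k=0}^Ju^k/k!$. Note that $J+3\le Q^5$. For $|u|\le K^{15}$, we have
\[
|E(u)-e^u|\le\sum_{k>J}(eK^{15}/k)^k\le2^{-J}\le K^{-15}.
\]
Define on $\TT^3$
\[
p_\nu=K^{-6}z^{\gamma_\nu}\,\overline{V_\nu}^{\,2}\,E(-G_\nu).
\]
By \eqref{eq:specG}, all frequencies of $p_\nu$ are at least $\gamma_\nu-(J+2)a_\nu\ge0$, so $p_\nu\in\polyn$. Their $j$-th coordinates are at most $(2Q^5+2+J)\max_{\nu'}a_{\nu',j}\le Q^{\ell^3_j}$, by \eqref{eq:leaf}. By \eqref{eq:G} and Lemma \ref{lem:tournament},
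\[
\sum_\nu|p_\nu|\le\sum_\nu B_\nu\big(e^{3-S_\nu}+K^{-15}\big)\le3e^3+1\le62.
\]

Next, $\widehat{V_\nu^2p_\nu}(\gamma_\nu)$ is the constant coefficient of $K^{-6}|V_\nu|^4E(-G_\nu)$. For $1\le k\le J$, it follows from \eqref{eq:specG} that each frequency $\xi$ of $G_\nu^k$ has a coordinate with $\xi_i\ge(Q^6-J)a_{\nu,i}>2a_{\nu,i}$. Since $\deg|V_\nu|^4\le2a_\nu$, these powers contribute nothing, and
\[
\widehat{V_\nu^2p_\nu}(\gamma_\nu)=K^{-6}\|V_\nu^2\|_2^2.
\]
The square of each of the three factors of $V_\nu$ has at most $2K^3\cdot2K\cdot2K$ frequencies. So $V_\nu^2$ has at most $512K^{15}$ nonzero coefficients, and their sum is $K^6$. The Cauchy--Schwarz inequality gives $\|V_\nu^2\|_2^2\ge K^{-3}/512$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{thm}\label{thm:K}
There is an absolute constant $C$ with the following property. For each integer $K\ge2$, there are a nonzero $p\in\polyn$ and a commuting triple $\Tbf$ of nilpotent contractive matrices such that
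\[
\|p(\Tbf)\|\ge C^{-1}K^6\|p\|_\infty,
\]
and both the degree of $p$ and the size of the matrices are at most $\exp(CK^8\log K)$.
\end{thm}

\begin{proof}
For signs $\varepsilon_\nu=\pm1$, let $p=\sum_\nu\varepsilon_\nu p_\nu$, with $p_\nu$ as in Proposition \ref{prop:poly}. Then $\|p\|_\infty\le62$. The average of $\sum_\nu\varepsilon_\nu\widehat{V_\nu^2p}(\gamma_\nu)$ over all choices of signs equals
\[
\sum_\nu\widehat{V_\nu^2p_\nu}(\gamma_\nu)\ge\frac{K^{15}}{512K^9}=\frac{K^6}{512}.
\]
Choose signs for which the modulus of the sum is at least $K^6/512$, and take $\Tbf$ from Proposition \ref{prop:tuple}. Then $\|p(\Tbf)\|\ge K^6/(512\Gamma_3)$. The bounds on the degree and the size follow from \eqref{eq:length} and $Q=8K^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
After decreasing $c$, it suffices to treat large $n$. Let $K$ be the largest integer with $CK^8\log K\le\log n$. Then $K^8\gtrsim\log n/\log\log n$. Theorem \ref{thm:K} now gives Theorem \ref{thm:main}, because $p(r\Tbf)\to p(\Tbf)$ as $r\to1^-$. Adding a zero direct summand to $\Tbf$ gives part (2) of the corollary.

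For (1), note that $z_4^n\,p(z_1/z_4,z_2/z_4,z_3/z_4)$ is a homogeneous polynomial of degree $n$ with the same supremum norm as $p$. Its value at $(T_1,T_2,T_3,I)$ is $p(\Tbf)$.

For (3), let $X$ be the Banach space of functions in the tridisc algebra for which
\[
\|f\|_X=\|f\|_\infty+\sup\Big\{|f(z)-f(w)|\Big(\log\frac1{|z-w|}\Big)^{\theta}~:~z,w\in\TT^3,\ 0<|z-w|<\tfrac12\Big\}
\]
is finite. If $p$ has degree at most $n$, then $|p(z)-p(w)|\lesssim\min(1,n|z-w|)\|p\|_\infty$ by Bernstein's inequality. Hence $\|p\|_X\lesssim(\log n)^\theta\|p\|_\infty$. For each commuting triple $\Tbf$ of strict contractions, the map $f\mapsto f(\Tbf)$ is bounded on $X$. If every $f\in X$ had finite Schur--Agler norm, the uniform boundedness principle would give $\widetilde C(3,n)=O((\log n)^\theta)$. This contradicts Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
Each of the three steps gains a factor $K^2$ in the norm. In its special variable, it multiplies the logarithm of the degree by about $K^2$, which matches the upper bound of \cite{Hartz}. In the other two variables, the factor is about $K^3$. The additional levels pay for the chains of length $K$ in Lemma \ref{lem:Z} (2), and this is the source of the exponent $6/8$. We do not know whether this loss can be avoided.
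\end{rem}

\end{document}
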